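# Infinite chess with finitely many pieces is Π¹₁-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether White can force mate from a finite chess position on ℤ². The problem is Π¹₁-complete, even when all pieces but one are fixed in advance. This answers a question of Stanley and proves a conjecture of Brumleve, Hamkins and Schlicht. We also prove that the game values of finite positions are exactly the computable ordinals, as conjectured by Evans and Hamkins.

## 1. Introduction

We use the standard rules of infinite chess [2, 4]. The board is ℤ², White pawns move north, and Black pawns move south. There is no promotion, castling, double pawn step, repetition rule or fifty-move rule. Infinite play is a draw. A position is *finite* if it has finitely many pieces.

*Game values* for White are defined recursively. A position in which Black is mated has value 0. With White to move, the value is the least value of a successor, plus one. With Black to move, it is the supremum of the values of the successors, provided there is a successor and all successors have values. White can force mate exactly from the positions that have a value.

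### Previous results

Stanley [8] asked whether it is decidable if White wins a given finite position. Brumleve, Hamkins and Schlicht [2] proved that mate-in-n is decidable. They conjectured that the general problem is "undecidable and indeed, not even arithmetic".

Following a question of Wästlund [9], Evans and Hamkins [4] studied the supremum $\omega_1^{\mathfrak{Ch}}$ of the values of finite positions. They recorded the observation of Blass and Welch that each such value is a computable ordinal, so $\omega_1^{\mathfrak{Ch}}\le\omega_1^{CK}$, and they conjectured equality. They gave a finite position of value ω, and the survey [3] reports the values ω·n. I recall informal announcements of finite positions of value ω², and know of no general construction.

With *infinitely* many pieces, the value ω⁴ was reached in [5]. Bolan and Tsevas [1] then simulated all open Gale–Stewart games with draws and obtained every countable ordinal. Their gadgets are used up as they are played, so they need infinitely many pieces.

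### New results

**Theorem 1.** There are finite positions $P_0,P_1,\dots$, with White to move and one king on each side, with the following properties.

1. They differ only in the square of one Black queen. In $P_n$ she stands on $(x_0+dn,\,y_0+dn)$, for fixed integers $x_0,y_0,d$.
2. The set $\{n:\text{White wins }P_n\}$ is Π¹₁-complete. The other $P_n$ are drawn.
3. The values of the won $P_n$ are unbounded in $\omega_1^{CK}$.

Consequently the winning-position problem for finite positions is Π¹₁-complete. The values of finite positions are exactly the computable ordinals, and $\omega_1^{\mathfrak{Ch}}=\omega_1^{CK}$.

**Theorem 2.**

1. There is a drawn finite position in which one computable White strategy defeats every hyperarithmetic Black strategy.
2. There is a finite position that White wins, but not by any computable strategy.

### Method

We use the key idea of Bolan and Tsevas. The kings are immobilized, play is forced by mate threats along long empty diagonals, and the edges of a graph are empty lines, which may cross freely.

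We add a reusable version of this mechanism, whose main line has no captures or pawn moves. White rooks fill all nodes of a finite graph except one, the *hole*. Black threatens mate through the hole. White must plug it with a neighbouring rook, which moves the hole. If Black ever stops forcing, White mates in two.

The hole acts as the instruction pointer of a counter machine. The counters are the distances of a few Black queens from the rest of the position. (As I recall, storing counters in distances was already suggested in the discussion of [8].)

## 2. Reduction to a simulation theorem

A *counter game* has counters $c_1,\dots,c_m\in\mathbb N$ and finitely many labels. Each label carries one of these instructions:

- **inc** $j$: add 1 to $c_j$;
- **dec** $j$: subtract 1 from $c_j$;
- **zero** $j$: assert that $c_j=0$;
- **guess** $j$: Black adds any natural number to $c_j$;
- **black** or **white**: that player chooses one of two next labels;
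- **halt**.

The first four specify a next label. A *configuration* is a label together with counter values. It is *stuck* if its instruction is halt, or dec $j$ with $c_j=0$, or zero $j$ with $c_j\ne0$. White wins if a stuck configuration is reached.

The usual test-and-decrement instruction is a Black choice between dec and zero, since the wrong choice is stuck at once. So counter games can evaluate any computable function as a subroutine [6].

**Theorem 3.** For every counter game there is a family of finite *clean* positions, with White to move and one king on each side. Each represents a configuration, and the following hold.

- **(I)** For a fixed label $q$, the configurations $(q;n,0,\dots,0)$ are represented by positions as in Theorem 1(1).
- **(W)** Fix a clean position and a White strategy τ in the counter game from its configuration. White has a τ-computable chess strategy under which every play either ends with Black mated or is infinite. Each infinite play computes an infinite play of the counter game that follows τ.
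- **(B)** Fix a clean position whose configuration is not stuck. Black has a strategy under which either White is mated, or play is infinite, or play reaches a clean position for a successor configuration. Unless the instruction is **white**, Black can prescribe the successor. The strategy is computable uniformly in these data.

### Proof of Theorems 1 and 2

We use three classical facts [7, Ch. 16].

- There is a uniformly computable sequence of nonempty trees $T_n\subseteq\mathbb N^{<\omega}$ such that $\{n:T_n\text{ is well-founded}\}$ is Π¹₁-complete.
- For such a sequence, the ranks of the well-founded $T_n$ are unbounded in $\omega_1^{CK}$.
- Some computable tree has an infinite path but no hyperarithmetic one.

Consider the following counter game with input $n$. It stores a sequence $s$, initially empty. In each round Black guesses a number $r$. The game halts if $s^\frown r\notin T_n$, and otherwise replaces $s$ by $s^\frown r$. White has no choices. Let $P_n$ be the starting position given by (I).

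By (W), White never loses $P_n$, and wins if $T_n$ is well-founded. If $T_n$ has an infinite path, Black avoids losing by (B). This proves Theorem 1(1) and (2). The general problem lies in Π¹₁: by open determinacy, White wins if and only if every Black strategy admits a finite play in which Black is mated.

Let $T_n$ be well-founded. Suppose a clean position at the start of a round stores $s$ and has value α. We show by induction on α that $s$ has rank at most α. Fix a child of $s$. Let Black steer towards it using (B), while White reduces the value at every move. White wins this play, so it passes through a clean position storing that child, of value less than α. Hence every child has rank less than α. This proves (3).

From a position of value α, positions of every smaller value are reachable, by induction on α. Positions reachable from finite positions are finite. With the upper bound from [4], this completes Theorem 1.

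For Theorem 2(1), run the same game on the tree in the third fact. The position is drawn. If a hyperarithmetic Black strategy survived White's computable strategy from (W), the resulting play would compute a hyperarithmetic path.

For Theorem 2(2), let $\varphi_e$ be the $e$th partial computable function. Black guesses $e$, White chooses a bit $b$, and Black guesses $t$. The game loops forever if $\varphi_e(e)$ outputs $b$ within $t$ steps, and halts otherwise. White wins this counter game, hence also the chess position. A computable winning chess strategy, played against the strategies in (B), would give a total computable function $b$ with $b(e)\ne\varphi_e(e)$ for all $e$. This is impossible. ∎

The rest of the paper proves Theorem 3. Fix a counter game and put $k=m+1$.

## 3. The network

We first describe a drawing made of horizontal, vertical and diagonal segments, some of them unbounded. These will become empty corridors in a block of Black pawns.

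White's king will stand at the origin. Two segments start there:

- the *mate file*, a bounded segment running north;
- the *long diagonal*, the ray $\{(-t,-t):t\ge0\}$.

*Nodes* are points, joined by horizontal and vertical *edges*. Most nodes have a *window*, a diagonal segment from the node to the mate file. The continuation of this diagonal on the other side of the node is the node's *back*. A Black queen on the back of an empty node threatens to run along the window and mate.

A *shuttle* $a\to b$ is a Black queen with two *stations*. One is on the back of the node $a$, her *entry*. The other is on the back of the node $b$, her *exit*. The stations are joined by a segment called her *rail*.

There are also $k$ Black queens $Q_1,\dots,Q_k$, the *rovers*, which live outside the block. They use special nodes called *ports*, whose backs are unbounded rays. Every other back ends at its last station.

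### 3.1 Modules

In *standard form*, a module has its nodes on the x-axis, and we name each node by its x-coordinate. Windows run southwest and backs run northeast. The station for node $a$ is $(a+3,3)$. Consecutive nodes are joined by an edge.

Modules are connected by edges called *wires*. In the table, "0:S" means that a wire is attached at node 0 and extends south from it.

| Module | Nodes | Shuttles | Inputs | Outputs |
|---|---|---|---|---|
| merge | 0, 10 | 0→10 | 0:N, 0:S | 10:E |
| split | 0, 10 | 0→10 | 0:N | 10:E, 10:S |
| bend | −10, 0 | 0→−10 | 0:S | −10:W |
| fork | −10, 0, 10 | 0→−10, 0→10 | 0:S | −10:W, 10:E |
| latch | −20, −10, 0, 10, 20, 30 | −10→−20, 0→10, 20→30 | 0:N, 10:S | −20:W, 30:E |
| port | −20, −10, 0 | −10→−20 | 0:S | −20:W |
| gate | −20, −10, 0, 10, 20 | 20→10, −10→−20 | 20:S | −20:W |
| sink | 0 | none | 0:S | none |

There are five special provisions.

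- In a fork, the shuttle 0→10 has stations (6,6) and (16,6).
- In a latch, nodes 0 and 10 are **not** joined by an edge.
- In a port module, node 0 is the port.
- In the gate, node 0 is called $g$ and has no window or back. A segment called the *spur* runs north from it.
- A sink has no window or back.

Unused inputs and outputs are omitted. A wire is directed from its *source*, an output node, to its *target*, an input node. The following properties can be read from the table.

- **(M1)** No edge meets a rail, and edges meet backs only at nodes. The only crossings within a module are between input wires and windows.
- **(M2)** The source $s$ of a wire is the exit of a shuttle $a\to s$. The half-line from $s$ along the wire meets the windows of $a$ and $s$ only at $s$.
- **(M3)** No edge continues a wire straight beyond its target, except the other input wire of a merge.

The hole is meant to travel *forward*, from inputs to outputs. In a latch it travels from 0 to −20, or from 10 to 30. White chooses the output of a split, and Black chooses the output of a fork.

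### 3.2 The program

We use one gate, and ports named $H_0,H_1,\dots,H_k,U,V,Z$. For $j\ge1$, the back of $H_j$ is the home of $Q_j$. Whenever several connections lead to one input, we join them by a tree of merges.

A *call* to $p$, where $p$ is a port or $g$, uses a latch of its own. The call begins at the input 0:N. The output −20:W leads to the module of $p$. The output of that module leads, through a tree of splits, to the input 10:S of every latch that calls $p$. The call ends at the output 30:E. The shuttle 0→10 records which latch made the call.

The *audit of $i$* is a call to $H_i$ followed by a sink.

The *step* $\langle p,j\rangle$ is a call to $p$ followed by a chain of splits, one for each $i\in\{1,\dots,k\}\setminus\{j\}$. One output of the split for $i$ leads to an audit of $i$, and the other continues. The intention is that $Q_j$ answers the call. If $Q_i$ answers instead, the audit punishes Black.

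Define four sequences of steps:

$$
\begin{aligned}
\mathrm{Inc}_j&=\langle U,j\rangle\,\langle H_0,j\rangle\,\langle V,j\rangle\,\langle H_j,j\rangle,\\
\mathrm{Dec}_j&=\langle V,j\rangle\,\langle H_0,j\rangle\,\langle U,j\rangle\,\langle H_j,j\rangle,\\
\mathrm{Zero}_j&=\langle Z,j\rangle\,\langle H_j,j\rangle,\\
\mathrm{Reload}&=\langle g,k\rangle\,\langle H_k,k\rangle.
\end{aligned}
$$

Each label of the counter game gets a *marker*, which is a merge with at most one input. The marker is followed by the implementation of the instruction, which leads on to the next markers.

- **inc**, **dec** and **zero** are implemented by $\mathrm{Inc}_j$, $\mathrm{Dec}_j$ and $\mathrm{Zero}_j$.
- **black**, **white** and **halt** are implemented by a fork, a split and a sink.
- **guess** $j$ is Reload followed by a fork. One output of the fork leaves the instruction. The other runs through $\mathrm{Dec}_k$ and $\mathrm{Inc}_j$ and returns to the fork.

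Thus $Q_k$ serves as fuel, and prevents Black from staying in a guessing loop forever.

### 3.3 The drawing

Let $\Delta=\{(x,y):|x|+|y-1|<1\}$. Let the mate file run from (0,0) to (0,2).

**Lemma 4.** After inserting bends and one-input merges into the connections, the network can be drawn with rational coordinates so that:

1. Each module is a small rotated or reflected copy of its standard form, and each window ends on the mate file.
2. The ports $H_0,\dots,H_k$ lie on the northeast side of Δ, with $H_0$ farthest east. The ports $U,Z$ lie on the northwest side and $V$ on the southeast side. Their backs point perpendicularly outwards.
3. The node $g$ is $(-\frac12,\frac12)$. The spur runs south to the point $I=(-\frac12,-\frac12)$ of the long diagonal.
4. Apart from the prescribed incidences, two segments meet only if each is a wire or a window. They then cross transversally at a point interior to both and on no third segment.

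*Proof.* At first treat modules as points. Each has at most one wire in each compass direction, and its parallel windows are represented by one segment.

Place the ports as in (2), with $|x|>1/4$, and place the gate as in (3). Rotate their standard forms so that the windows point into Δ. Their input and output wires then also extend into Δ, and the spur points south. Place all other modules, in standard orientation, in the open eastern half of Δ.

Draw each connection as a path of at least three alternately horizontal and vertical segments, with the required first and last directions. Crossings are allowed. Keep the path within the two open halves of Δ, except that it may change halves by a detour with two outer corners $(u,h)$ and $(-u',h)$, where

$$0<u,u'<\tfrac1{10},\qquad 2<h<2+\min(u,u').$$

Each corner needs a module. With windows running southwest, the one-input merges and the bend realize the changes of heading north→east, south→east and north→west. Their reflections in $x=y$ realize east→north, west→north and east→south. By symmetry, any turn can be realized with windows in any diagonal direction other than the sum of its two headings.

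From a corner inside Δ, two diagonal directions lead to the mate file, so one of them is available. At $(u,h)$ use southwest, and at $(-u',h)$ use southeast. These are available in both directions of travel.

No wire meets the mate file. No wire or window crosses a port's back, the spur or the long diagonal. The remaining unwanted coincidences are overlaps, triple points, and segments through the wrong module. Each imposes a nontrivial linear equation on the positions of the original modules and of the intermediate path segments. A small rational perturbation avoids them all.

Finally, replace each point by a copy of its module at a small rational scale ε. Shift the first and last segments of each path by $O(\varepsilon)$ to meet the correct nodes, and put the entry of each corner module at its corner. Near a module we see its standard form, to which (M1) applies. Elsewhere, for small ε, we see only transversal double crossings. ∎

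## 4. The position

Call the endpoints and intersection points of segments *vertices*. Put $L=4k+2$. Scale the drawing so that all vertices have coordinates divisible by $L$, and each vertex is more than 1000 squares from every segment not containing it.

Choose a square for Black's king more than 1000 squares from the drawing. Choose a *box* $[-N,N]^2$ containing this square and all vertices, with a margin of 1000. **Fill every square of the box that is not on the drawing with a Black pawn.** Then make the following changes.

**White's king.** Put it on (0,0). Empty the squares (±1,1), and put Black bishops on (±1,2).

**Black's king.** In coordinates centred on this king, put Black rooks on (0,3), (1,5), (2,7). Put Black knights on (2,3), (3,5), (4,7), and a White knight on (3,6).

Both regions are shown below. Capitals are White, dots are empty, and stars are the two Black pawns on the White knight's route.

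```
                         p p p r p n p
p p p . p p p            p p p p N p p
p p b . b p p            p p r p n p p
p p . . . p p            p p p * p p p
p p p K p p p            p r p n p p p
p p . p p p p            p p * p p p p
p . p p p p p            p p p p p p p
. p p p p p p            p k p p p p p
                         p p p p p p p
```

**Guards.** For each node $v$ with a window, put a White pawn on whichever of $v+(\pm1,-1)$ is off the line of that window. This pawn protects $v$ and is called its *guard*. Give $I$ a guard on $I+(1,-1)$.

**The spur.** Empty the four squares $g+(\pm1,1)$, $I+(-1,1)$ and $I+(2,0)$. Now no Black pawn attacks $g$, $I$, or the guard of $I$.

**Test pawns.** Let the back of $H_j$ lie on the line $x-y=a_j$. For $j\ge1$ put $d_j=a_0-a_j$, a positive multiple of $L$. Fix a multiple $R>3N$ of $L$, and define

$$h_j(r)=R+2j+d_jr .$$

*Height* means y-coordinate. For each $1\le j\le m$, put a Black pawn immediately south of the square of height $h_j(0)$ on the back of $H_j$. Put another Black pawn on the back of $Z$ at height $R+2k+1$. From now on, the back of $Z$ means only the part between $Z$ and this pawn.

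### Clean positions

A *clean position* for $(q;c_1,\dots,c_m)$ has White to move and the following further pieces.

- Every node holds a White rook, except the entry of the marker of $q$. That node is the hole.
- The shuttle of this marker is at her entry station. Every other shuttle is at her exit station.
- For $j\le m$, the rover $Q_j$ is on the back of $H_j$ at height $h_j(c_j)$.
- The rover $Q_k$ is on the back of $H_k$, at any height that is at least $R$ and congruent to $2k$ modulo $L$.

These positions are finite. Fixing the height of $Q_k$ gives (I).

### Elementary facts

Inside the box, a long straight run that does not follow the drawing is blocked by many Black pawns. In particular, while the pawns are in place:

- A shuttle at a station can move only along her rail or along the diagonal of the back she is on.
- A rover outside the box or on its rim can get past the rim only along a port's back or the long diagonal, and only if she is already on that line.
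- A White rook moves along edges or the spur, possibly ending its move by capturing a pawn.

**Lemma 5 (the kings).**

1. White's king has no move while the pieces around it are in place.
2. White's knight cannot check in one move. In the coordinates centred on Black's king, it mates by capturing on (2,4) and then on (1,2). The Black pieces in that region cannot prevent this.

*Proof.* (1) The bishops cover (0,1). The pawns on (±2,2), (±2,1) and (±2,0) cover (±1,1), (±1,0) and (±1,−1). The pawns on (±1,0) cover (0,−1).

(2) The knight starts six ranks from the king, so it cannot check in one move. The six squares from which a pawn would attack (3,6), (2,4) or (1,2) hold rooks and knights. None of these attacks any of those three squares. Initially no Black piece in the region can move. After the first capture, the only such move is the pawn push to (3,6), which changes nothing. The second capture is a smothered mate. ∎

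**Lemma 6 (the rovers).**

1. A queen move between the back of any $H_i$ and the back of $U$ or $Z$ is horizontal. A move between the back of $H_i$ and the back of $V$ is vertical. No move joins the back of $H_i$ to the long diagonal.
2. Suppose $Q_j$ starts at home and moves successively to the backs listed in $\mathrm{Inc}_j$, $\mathrm{Dec}_j$ or $\mathrm{Zero}_j$. Her height changes by $d_j$, $-d_j$ or 0 respectively.
3. Let $j\le m$ and let $Q_j$ be at home at height $h_j(r)$. She cannot make the first move of $\mathrm{Dec}_j$ if $r=0$, or of $\mathrm{Zero}_j$ if $r>0$.
4. Suppose the rovers stand as in a clean position. For $j\le m$, the moves in (2) are unobstructed except as stated in (3). The moves of $\mathrm{Dec}_k$ are unobstructed if the final height is at least $R$.

*Proof.* (1) In the coordinates of Lemma 4, the relevant rays satisfy:

| Ray | Conditions |
|---|---|
| back of $H_i$ | $x>0,\quad y>1,\quad x+y\ge2,\quad -2<x-y<0$ |
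| back of $U$ or $Z$ | $x<0,\quad x+y<2,\quad x-y\le-2$ |
| back of $V$ | $y<1,\quad x+y<2,\quad x-y\ge0$ |
| long diagonal | $x=y\le0$ |

A queen move preserves one of $x$, $y$, $x+y$, $x-y$. The claims follow.

(2) In $\mathrm{Inc}_j$, two horizontal moves take $(y+a_j,y)$ to $(y+a_0,y)$. Two vertical moves then take her to $(y+a_0,\,y+d_j)$. The sequence $\mathrm{Dec}_j$ reverses this, and $\mathrm{Zero}_j$ stays on one rank.

(3) If $r=0$, a test pawn blocks her way south. If $r>0$, then $h_j(r)>R+2k+1$, so her rank misses the back of $Z$.

(4) The ranks and files used by $Q_j$ miss the box and are congruent to $2j$ modulo $L$. Both coordinates of another rover $Q_i$ are congruent to $2i$. All test pawns are on odd ranks. The only one that can lie on a file used by $Q_j$ is her own, on the file of her home square for the value 0. That file is used only by a decrement from 0. ∎

## 5. White's strategy: proof of (W)

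A node is *dead* if its guard has recaptured on it. A surviving rover is *away* if she is not on the back of any of $H_0,\dots,H_k$.

A position with Black to move and a designated empty node, the hole, is *regular* if the following hold.

- **(R1)** The kings, White's knight and all other Black pieces except queens are on their initial squares. Every node other than the hole holds a rook or is dead, except possibly $g$ in cases (b) and (c) below. Each guard is in place unless it has recaptured. The interiors of the edges and of the spur are empty.
- **(R2)** Each surviving shuttle is at one of her stations. Each surviving rover is outside the box or on its rim. No back holds two queens. The backs of the hole and of dead nodes hold none.
- **(R3)** At most one rover is away. None is away if the hole is $U$, $V$, $Z$ or $g$.
- **(R4)** If the hole is $g$, the long diagonal holds only White's king. Otherwise one of these cases applies:
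  - (a) $g$ holds a rook, and the long diagonal holds only White's king;
  - (b) $I$ holds a rook;
  - (c) $I$ holds its guard, and no rover is away.

We distinguish three kinds of Black move from a regular position.

- An *attack* moves a queen onto the back of the hole. If the hole is $g$, an attack instead moves a rover to a square from which she can next move onto the long diagonal. At a sink there is no attack.
- A *sacrifice* is a queen's capture of the rook on a node from its back, or of the rook on $I$ from the long diagonal.
- A *diagonal check* moves a rover onto the long diagonal in case (a).

Every other move is *idle*. This includes every pawn move and pawn capture.

**Lemma 7.** After an idle move from a regular position, White forces mate.

*Proof.* White is not in check, and makes the first knight capture of Lemma 5. Black must now check at every move or be mated. He is never stalemated, since pawns on the southern rim can move. We show that his checks run out.

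Only queens can check. The bishops are on the wrong colour, and Black's rooks and knights are enclosed. Bringing a pawn to (±1,1) takes a bishop move and two pawn moves.

After the idle move, each queen is on a rail, on a back, on the long diagonal beyond $I$, or outside the box. All these places are far from the mate file. The only open routes from them to the mate file, or to the neighbourhood of White's king, are the windows and the long diagonal. All other routes are blocked by many pawns, so a single pawn move makes no difference. The same holds for the lines through White's king other than the mate file and the long diagonal.

Every node with a window is occupied, except the hole. No queen is on the back of the hole, because the move was not an attack. Moving the test pawn of $Z$ cannot uncover a queen behind the hole, by (R3). So checks can come only along the long diagonal. The exchanges below open no window.

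*The hole is $g$.* The move was not an attack. By (R3) and Lemma 6(1), no rover can reach the long diagonal.

*Case (a).* No queen is on the long diagonal after the idle move. That move cannot have captured the rook on $g$ or the guard of $I$. Nor can it have obstructed the spur, which is vertical and closed at its top by the rook. If a rover now checks, she lands beyond $I$, and White interposes the rook on $I$. The only further check is her capture on $I$, and the guard recaptures. No other queen is on the long diagonal, so there are no more checks.

*Case (b).* By (R3) and Lemma 6(1), at most one queen is on the long diagonal after the idle move. The only possible check is her capture on $I$. The guard recaptures and the checks end.

*Case (c).* No queen is on the long diagonal after the idle move, and the pawn on $I$ shields the king. ∎

### The strategy

White answers an idle move by Lemma 7, a sacrifice by recapturing with the guard, and a diagonal check by moving the rook from $g$ to $I$.

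He answers an attack by moving the hole forward. That is, he fills it with the rook from the next node. He treats the initial clean position as if Black had just attacked. Where there is a choice, he proceeds as follows.

- At a fork, he sends the hole to the exit of the shuttle that attacked.
- At the split of a **white** instruction, he follows τ.
- When returning from a call, he heads for the latch that made it.
- He enters an audit of $i$ exactly when $H_i$ holds a rook and its back is empty.

**Lemma 8.** Until Black makes an idle move, this strategy is legal and always produces a regular position.

*Proof.* The answers to sacrifices and diagonal checks preserve regularity. For attacks, we must check that the next node holds a rook and has no queen on its back, and that (R3) and (R4) persist. A sink holds a rook and has no back. We consider the other nodes.

*Entries and exits.* A shuttle changes station only by attacking. Once she attacks at her entry, the hole reaches her exit before it can return to her entry. For the middle shuttle of a latch, this holds because White returns to the calling latch. Also, White sends the hole to an exit only after its shuttle has attacked at her entry.

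So when the hole is about to move to an entry, the surviving shuttles of that entry are at their exits. When it is about to move to an exit, its shuttle has left that exit. In both cases the back is empty.

The node is not dead either. A shuttle sacrificed at her exit never attacks at her entry again, so that exit is never needed again. If she is sacrificed at her entry, Black cannot attack at her exit, so the hole never gets past it.

*Ports and $g$.* Call a step $\langle p,j\rangle$ *faithful* if the attack at $p$ is made by $Q_j$. Steps alternate between *outward* steps, with $p\in\{U,V,Z,g\}$, and *inward* steps, with $p\in\{H_0,\dots,H_k\}$. An outward step and the following inward step have the same $j$.

Suppose all steps so far have been faithful. Every rover other than the current $Q_j$ is at home or was sacrificed there, so White has entered no audit.

A rover that has been sacrificed cannot make an inward step. Neither can one that has given a diagonal check, by Lemma 6(1). Hence at the start of each outward step no rover is away, no diagonal check has been given, and $U,V,Z,g$ all hold rooks.

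At an inward step to $H_0$, any rover that previously attacked there has since made an outward step. So $H_0$ holds a rook and its back is empty. The same holds at an inward step to $H_j$, because $Q_j$ left home at the start of the current sequence of steps.

Now consider the first unfaithful step $\langle p,j\rangle$, in which $Q_i$ attacks for some $i\ne j$. She has left the back of $H_i$. (When $p=g$, this follows from Lemma 6(1).) So $H_i$ holds a rook and has an empty back. This remains true until White enters the audit of $i$, which he does before any other call. The hole then goes through $H_i$ to a sink, unless it stops earlier.

During this last phase, only $Q_i$ can be away if the step was outward, and only $Q_j$ if it was inward. The hole never returns to $U,V,Z$ or $g$, so no further rover becomes away. Thus (R3) and (R4) persist. ∎

By Lemmas 7 and 8, every finite completed play ends with Black mated.

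Consider an infinite play. It has no idle move, finitely many sacrifices, and at most one diagonal check. So the hole moves forward infinitely often. It never reaches a sink, and therefore every step is faithful.

By Lemma 6(2) and (3), the heights of $Q_1,\dots,Q_m$ track the counters exactly, and no stuck instruction is completed. Each pass through a guessing loop lowers the home height of $Q_k$ by $d_k$. That height stays positive, so every guessing loop ends.

The play therefore executes infinitely many instructions correctly, with White's choices following τ. These can be read off computably from the play, and White's strategy is τ-computable. This proves (W).

## 6. Black's strategy: proof of (B)

Black always attacks the hole.

- At an entry or exit he uses its shuttle. At the entry of a fork he uses the shuttle for the output he wants. If White moves the hole straight back, Black repeats that choice.
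- At the port in a step $\langle p,j\rangle$ he uses $Q_j$.
- At $g$ he moves $Q_k$ from $(x,y)$ to $(x-t,y+t)$, where $t$ is a large multiple of $L$.

The last move is unobstructed. Its line misses the box and the test pawn of $Z$, and has $x+y\equiv4k\pmod L$. Each other rover $Q_i$ has $x+y\equiv4i$, and the other test pawns have $x+y$ odd.

For large $t$, the rover lands west and north of all other pieces. She can then reach the long diagonal along her file, so the move is an attack. In the next step she returns home along her rank, at height $y+t$.

To guess the number $r$, Black takes $t\ge rd_k$ and goes round the guessing loop $r$ times. All other rover moves are available by Lemma 6(4), since the configuration is not stuck.

Call a rook *tied* if a queen stands on the back of its node. If a tied rook leaves its node, that queen runs along the window and mates. Indeed, White's king cannot move, and no White piece can reach the mate file.

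We maintain the following invariant after each Black attack at the hole $v$.

> **(J)** No piece has been captured. Only queens have moved for Black, and only rooks for White. Every node other than $v$ holds a rook. Every shuttle is at her exit, except the one that has just attacked if $v$ is her entry, and the middle shuttle of a latch whose call has passed node 0 but not yet reached node 10.

It holds in a clean position.

**Lemma 9.** Under (J), White is mated by force unless he fills $v$ with an untied rook from a neighbouring node.

*Proof.* White has no check, and moving a tied rook loses at once.

Suppose $v=g$ and White does not fill it. Then $Q_k$ checks on the long diagonal. White could interpose only on $I$, using a rook on $g$ or the spur. There is no such rook, so this is mate.

Now suppose $v\ne g$. Black threatens mate along the window of $v$. By (M1) and Lemma 4, White cannot capture the attacking queen. No guard can move onto the window. So the only defence other than filling $v$ is to put a rook on a point $c$ where a wire crosses the window.

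Let this wire have source $s$ and target $t$. By (M2), $v$ is not the entry of the shuttle whose exit is $s$. So the rook on $s$ is tied, by (J).

By (M3), the only edge that can continue the wire beyond $t$ is a second input wire, with source $s'$. The half-line from $s'$ along that wire also contains $c$. The same argument shows that the rook on $s'$ is tied.

White must therefore block with the rook from $t$. Black captures it on $c$ with the attacking queen, renewing the threat. No third segment passes through $c$, so only the rooks on $s$ and $s'$ could recapture, and both are tied.

White can only block again at a crossing nearer the mate file, and the same argument applies there. There are finitely many crossings, so he is mated. ∎

It remains to see where untied rooks can take the hole.

1. **$v$ is an entry joined by an edge to its exit.** Each preceding node is the source of a wire, or a latch node or port at which Black has just attacked, or $g$. Except for $g$, its rook is tied. If White fills $v$ from $g$, then $Q_k$, who has just attacked at $g$, mates on the long diagonal. At a fork, the rook on the unchosen exit is also tied. So the hole must go to the exit of the attacking shuttle.

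2. **$v$ is the exit of such a shuttle.** White may move the hole forward to a node whose rook is untied. He may also move it back to the entry. In that case Black attacks there again and the earlier position recurs.

3. **$v$ is a port, $g$, or node 0 or 10 of a latch.** The preceding rook is tied, so the hole must move forward.

Thus, apart from repetitions, the hole moves forward and (J) is maintained.

When the hole returns from a call, the rook on node 10 of every latch except the caller is tied. So it can return only to the correct latch. If White enters an audit of $i$, then $Q_i$ is at home and the rook on $H_i$ is tied. The hole cannot enter $H_i$, and never reaches the audit's sink. After either wrong turn, White can only repeat moves forever or be mated.

So Black always has his prescribed attack. Unless White is mated or play continues forever, the hole traverses the current instruction and reaches the next marker. By Lemma 6, Black's attack there produces a clean position for the successor configuration. White selects that successor only at a **white** instruction.

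This proves (B), and completes the proofs of Theorems 3, 1 and 2. ∎

## References

1. M. Bolan and A. Tsevas, *Universality of infinite chess*, arXiv:2602.14277 (2026).
2. D. Brumleve, J. D. Hamkins and P. Schlicht, *The mate-in-n problem of infinite chess is decidable*, Computability in Europe 2012; arXiv:1201.5597.
3. J. Brunner, *Infinite chess*, MIT course 18.204 paper (2018).
4. C. D. A. Evans and J. D. Hamkins, *Transfinite game values in infinite chess*, Integers 14 (2014), G2; arXiv:1302.4377.
5. C. D. A. Evans, J. D. Hamkins and N. L. Perlmutter, *A position in infinite chess with game value ω⁴*, Integers 17 (2017), G4.
6. M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.
7. H. Rogers, *Theory of Recursive Functions and Effective Computability*, McGraw-Hill, 1967.
8. R. Stanley, *Decidability of chess on an infinite board*, MathOverflow question 27967 (2010).
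9. J. Wästlund, *Checkmate in ω moves?*, MathOverflow question 63423 (2011).
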